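\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref,geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}\def\EE{{\mathbb E}}\def\HH{{\mathbb H}}
\def\RR{{\mathbb R}}\def\TT{{\mathbb T}}\def\PP{{\mathbb P}}
\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}\def\cG{{\mathcal G}}
\def\cT{{\mathcal T}}\def\cW{{\mathcal W}}
\def\sc{{\mathsf c}}\def\sD{{\mathsf D}}\def\sG{{\mathsf G}}\def\sS{{\mathsf S}}
\def\fd{{\mathfrak d}}
\def\Tr{\operatorname{Tr}}\def\dv{\operatorname{div}}
\def\Im{\operatorname{Im}}\def\Re{\operatorname{Re}}

\title[Twisted Laplacians and the sine process]{Twisted Laplacians of large genus\\ and the sine process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marklof and Monk showed that a smoothed number variance of twisted Laplacians on random hyperbolic surfaces matches that of the Gaussian Unitary Ensemble, in spectral windows that contain a number of levels proportional to the genus. We prove GUE statistics at the scale of the mean level spacing. At every fixed energy above $1/4$, the rescaled eigenvalues converge to the sine process as the genus tends to infinity, and the level spacings of a typical individual operator follow Gaudin's law. Only the Aharonov-Bohm flux needs to be random. The surfaces may be any sequence with a uniform spectral gap and few short loops, which covers both Weil-Petersson typical surfaces and arithmetic congruence surfaces.
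\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Bohigas, Giannoni and Schmit \cite{BGS} predicted that the energy levels of a classically chaotic system, seen at the scale of their mean spacing, are distributed like the eigenvalues of a large random matrix. Hyperbolic surfaces are a standard test case. Rudnick \cite{Rudnick} found the GOE variance for smooth eigenvalue counts on Weil-Petersson random surfaces, and Naud \cite{Naud} found the GOE and GUE variances for random covers. Marklof and Monk \cite{MM} built the moduli space of Laplacians twisted by a magnetic flux, and obtained the GUE variance on average over that space. The use of a flux average goes back to Fishman and Keating \cite{FK}.

In these results the genus tends to infinity before the spectral window shrinks. The window thus contains a number of levels comparable to the genus, and neither level repulsion nor the spacing distribution is visible. The polynomial method gives access to windows whose width is a small negative power of the area \cite{HMT,KT}. The scale of the level spacing has recently been reached for random regular graphs of fixed degree \cite{OpenAI,HHW}. We know of no result in the literature at this scale for hyperbolic surfaces. The purpose of this paper is to prove one, for the ensemble of \cite{MM} with continuous flux, and also for fixed surfaces on which only the flux is random.

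Let $X=\Gamma\backslash\HH$ be a compact connected oriented hyperbolic surface of genus $g$ and area $V=4\pi(g-1)$. We write $\Delta$ for the \emph{non-negative} Laplacian. For a unitary character $\chi$ of $\Gamma$, the twisted Laplacian $\Delta_\chi$ is $\Delta$ acting on functions with $\psi(\gamma x)=\chi(\gamma)\psi(x)$. Its eigenvalues are $\lambda_0\le\lambda_1\le\dots$, and their mean density near $E=\frac14+s^2$ is $V\varrho(E)$, where
\[
\varrho(E)=\frac{\tanh(\pi s)}{4\pi}.
\]
The characters form a torus $\TT$ of dimension $2g$, which we equip with its Haar probability measure.

Fix positive constants $\lambda_*,A_*,a_*$. We call $X$ \emph{admissible} if the first non-zero eigenvalue of its untwisted Laplacian is at least $\lambda_*$, and
\begin{equation}\label{loops}
\#\{\gamma\in\Gamma: d(x,\gamma x)\le t\}\le A_*t\qquad (x\in\HH,\ 1\le t\le a_*\log g).
\end{equation}
Short closed geodesics are allowed. A similar loop-counting hypothesis appears in \cite{GLST}. The \emph{sine process} is the determinantal point process with kernel $\sin\pi(x-y)/\pi(x-y)$, which is the bulk limit of the GUE.

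\begin{thm}\label{thm1}
Let $X$ run through a sequence of admissible surfaces with $g\to\infty$, and let $E$, which may depend on $X$, stay in a compact subset of $(\frac14,\infty)$. If $\chi$ is Haar distributed, then the point process
\begin{equation}\label{process}
\sum_j\delta_{V\varrho(E)(\lambda_j-E)}
\end{equation}
converges in distribution, for the vague topology, to the sine process.
\end{thm}

The theorem applies to principal congruence covers of a compact arithmetic surface. Their systole is $\gg\log g$ \cite{BuserSarnak,KSV}, and they have a uniform gap by Selberg's theorem and the Jacquet-Langlands correspondence. Without flux, arithmetic surfaces are the classical exception to the conjecture \cite{LuoSarnak}.

Let $\mu_{g,\infty}$ be the measure of \cite{MM}: the surface is Weil-Petersson distributed and, given the surface, the character is Haar distributed.

\begin{thm}\label{thm2}
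Fix $E>\frac14$. Under $\mu_{g,\infty}$, the process \eqref{process} converges in distribution to the sine process as $g\to\infty$.
\end{thm}

The conjecture of \cite{BGS} concerns the spacings of a single operator, and we obtain it in this form too.

\begin{thm}\label{thm3}
Fix $\frac14<E_1<E_2$. In the setting of Theorem \ref{thm1} or Theorem \ref{thm2}, the empirical distribution of the spacings
\[
V\varrho(\lambda_j)(\lambda_{j+1}-\lambda_j),\qquad \lambda_j\in[E_1,E_2],
\]
converges weakly, in probability, to Gaudin's distribution (the spacing distribution of the sine process).
\end{thm}

Along the way we prove a local law down to windows of width $g^{-1+\epsilon}$, and the bound $\|u\|_\infty\le g^{-1/2+\epsilon}\|u\|_2$ for twisted eigenfunctions in the bulk. As in \cite{Rudnick,MM}, our limit is that of large genus at bounded energy. We do not treat the high energy limit, nor the discrete fluxes and Dirac operators of \cite{MM}.

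The proof does not use the trace formula. Its only probabilistic tool is integration by parts on $\TT$. The difficulty is that a flux is locally a pure gauge and cannot be resampled locally. We therefore construct vector fields on $\TT$ whose divergence reproduces the resolvent, and deduce an approximate Wick rule from them.

Several ideas come from earlier work. The last step uses the theorem of Bourgade and Huang \cite{BH} that loop equations characterise the sine process. Fourth moments of eigenvectors also serve as the input for loop equations in \cite{HHW}, where they are obtained by an entropy argument. High moment bounds by integration by parts are standard for local laws \cite{HKR}, and self-consistent equations for squared resolvent entries come from band matrices \cite{EKYY}. Moving the spectral parameter away from the real axis is a static form of the method of characteristics \cite{vSW}. Nevo's theorem is used as in \cite{LMS}.

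The paper is organised as follows. Section \ref{secForms} collects facts on harmonic forms and spectral gaps, and Section \ref{secRes} computes the dependence of the resolvent on the flux. The main lemmas are in Section \ref{secMain}, and they give the local law in Section \ref{secLocal}. In Section \ref{secCov} we show that, in a small spectral window, an infinitesimal change of flux has the covariance of a GUE matrix. Theorem \ref{thm1} is proved in Section \ref{secProof}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{secWP}.

\section{Harmonic forms and random flux}\label{secForms}

Until Section \ref{secWP}, $X$ is admissible and $g$ is large. We fix a compact interval $I\subset(\frac14,\infty)$ whose interior contains a compact set of all the energies considered. Constants depend only on $\lambda_*,A_*,a_*,I$, and $c>0$ may change from line to line. Averages over $X$ are written $\langle\cdot\rangle$. We fix a smooth $\zeta:\RR\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

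We write $a\prec b$, or $a=O_\prec(b)$, if for all $\epsilon,D>0$ we have $\PP(|a|>V^\epsilon b)\le V^{-D}$ for large $V$, uniformly in all parameters. The same notation is used for deterministic quantities. Our random variables, and their Lipschitz constants in the parameters, are bounded by powers of $V$. Such estimates therefore hold simultaneously for all parameter values, and may be integrated and used inside expectations.

By \eqref{loops} the systole is $\gg1$. Together with the gap this gives $\operatorname{diam}X\ll\log V$. All points of $\HH$ below are taken within distance $O(\log V)$ of a base point $o$.

Let $\omega_1,\dots,\omega_{2g}$ be an orthonormal basis of the real harmonic $1$-forms on $X$. The map $\theta\mapsto\chi$, $\chi(\gamma)=\exp(i\int_o^{\gamma o}\theta)$, identifies $\TT$ with the harmonic forms modulo a lattice. We write $\partial_\omega$ for the derivative in the direction $\omega$, extended complex linearly, and $\partial_a=\partial_{\omega_a}$. A vector field on $\TT$ is a random complex harmonic form $Z=\sum Z_a\omega_a$. With $\dv Z=\sum\partial_aZ_a$, we have
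\begin{equation}\label{ibp}
\EE[\Psi\dv Z]=-\EE[\partial_Z\Psi]
\end{equation}
for Lipschitz $\Psi$.

\begin{lem}\label{lemStein}
Let $Y$ be a smooth function on $\TT$, $Z$ a smooth vector field, and $\vartheta:\TT\to[0,1]$ Lipschitz. Let $\alpha\ge V^{-C}$ be deterministic. If, on the support of $\vartheta$,
\[
|Y-\dv Z|+|\partial_Z\vartheta|\prec\alpha,\qquad |\partial_ZY|+|\partial_Z\overline Y|\prec\alpha^2,
\]
then $\vartheta Y\prec\alpha$.
\end{lem}

\begin{proof}
Taking $\Psi=\vartheta^{2p}Y^{p-1}\overline Y^p$ in \eqref{ibp} gives
\[
\EE|\vartheta Y|^{2p}\prec\alpha\,\EE|\vartheta Y|^{2p-1}+\alpha^2\,\EE|\vartheta Y|^{2p-2}+\alpha^{2p}.
\]
Now apply the inequalities of Young and Markov, with $p$ large.
\end{proof}

Let $K(p,q)=\sum_a\omega_a(p)\otimes\omega_a(q)$ be the kernel of the projection $P$ onto harmonic forms, lifted to $\HH\times\HH$, and put $\kappa(p)=\sum_a|\omega_a(p)|^2$. The mean value property in the disc model shows that the corresponding kernel $K_\HH(p,q)$ of $\HH$ is $\frac1{4\pi}\cosh^{-2}(d(p,q)/2)$ times parallel transport. Let $K_\sigma$ be the heat kernel on $1$-forms of $\HH$, and put $\ell_0=\frac14a_*\log g$.

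\begin{lem}\label{lemK}
We have $|K|\ll1$, $\int_X|K(p,q)|\,dq\ll\log V$ and, for some $c_0>0$,
\begin{equation}\label{Kapprox}
K(p,q)=\sum_{\gamma:\,d(p,\gamma q)\le\ell_0}K_\HH(p,\gamma q)+O(V^{-c_0}).
\end{equation}
For $\sigma\ge1$, the periodisation of $K_\sigma$ differs from $P$ by at most $e^{-\lambda_*\sigma}$ in operator norm, and
\[
\int_\HH|K_\sigma|\ll\sigma,\qquad\int_{d>20\sigma}|K_\sigma|\ll e^{-\sigma},\qquad\|K_\sigma-K_\HH\|_{L^2(\HH)}\ll e^{-\sigma/4}.
\]
\end{lem}

\begin{proof}
By the Hodge decomposition, the heat operator on $1$-forms at time $\sigma$ is
\[
P+\int_\sigma^\infty\big(de^{-t\Delta}d^*+\ast\, de^{-t\Delta}d^*\ast^{-1}\big)\,dt,
\]
both on $X$ and on $\HH$. For $t\ge1$ the kernel of the integrand has $L^1$ norm $\ll1$ in each variable. Its $L^2$ and $L^\infty$ norms are $\ll e^{-\lambda_*t}$ on $X$ and $\ll e^{-t/4}$ on $\HH$. Splitting the integral at $t=C\log V$ gives the $L^1$ bound for $K$. Kato's inequality gives $|K_\sigma|\ll e^{\sigma-d^2/4\sigma}$, and the other claims on $K_\sigma$ follow. For \eqref{Kapprox}, take $\sigma=\ell_0/20$ and use \eqref{loops}.
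\end{proof}

We fix $\ell$, a small constant multiple of $\log V$, such that $20\ell\le\ell_0$ and $V^{-c_0}\le e^{-10\ell}$. By \eqref{loops} and Lemma \ref{lemK}, a $1$-form $\xi$ supported in a ball of radius $\ell$ in $\HH$ satisfies
\begin{equation}\label{push}
\Big\|\int K(\cdot,p)\xi(p)\,dp\Big\|_{L^q(X)}\prec\|\xi\|_{L^q(\HH)}\qquad(q=1,2,\infty).
\end{equation}
The effect of short loops is measured by
\[
\tau(p)=\sum_{\gamma\ne1,\ d(p,\gamma p)\le2\ell_0}e^{-d(p,\gamma p)/2}.
\]

\begin{lem}\label{lemThin}
We have $\tau\prec1$, $\int_{B(x,\ell)}\tau\prec1$ for every $x$, and $\langle\tau\rangle\prec e^{-\ell}$.
\end{lem}

\begin{proof}
Only $O(\log V)$ elements $\gamma$ contribute on $B(x,\ell)$. In Fermi coordinates $(t,t')$ about the axis of $\gamma$, the area element is $\cosh t\,dt\,dt'$ and $e^{-d(p,\gamma p)/2}\ll1/\cosh t$. The ball lies in a coordinate square of side $2\ell$. This proves the second claim, and the third follows by averaging over $x$.
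\end{proof}

The next lemma expresses the breaking of time-reversal symmetry.

\begin{lem}\label{lemGap}
There is $\lambda'>0$ such that $\Delta_{\chi^2}\ge\lambda'$ with probability $1-O_D(V^{-D})$ for all $D$.
\end{lem}

\begin{proof}
The character $\chi^2$ is also Haar distributed. Let $\mathcal A\subset\TT$ be the set of $\theta$ for which $(d+i\theta)^*(d+i\theta)$ has an eigenvalue below $\lambda'$. Let $\omega$ be an independent Gaussian harmonic form with covariance $t\cdot\mathrm{Id}$, where $t$ is a small constant. The heat operator of $\TT$ is positive definite, so $\PP(\theta\in\mathcal A,\ \theta+\omega\in\mathcal A)\ge\PP(\mathcal A)^2$. By Gaussian concentration and $\|\omega\|_4\ll\|\omega\|_2$, we have
\[
\langle|\omega|^2\rangle\asymp t,\qquad\langle|\omega|^4\rangle\ll t^2
\]
outside an event of probability $O_D(V^{-D})$. It suffices to show that $\theta$ and $\theta+\omega$ cannot then both lie in $\mathcal A$.

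Suppose they do, with ground states $u,u'$ of mean square one. By Kato's inequality and the gap, $|u|$ and $|u'|$ are within $O(\sqrt{\lambda'})$ of $1$ in mean square. Put $v=u/\max(1,|u|)$, define $v'$ likewise, and let $w=\bar vv'$. Then $|w|\le1$ and $\langle|(d+i\omega)w|^2\rangle\le4\lambda'$. If $\lambda'\le t$, it follows that $\langle|dw|^2\rangle\ll t$. Hence $w$ has variance $\ll t$, and $|\langle w\rangle|\ge\frac12$. Since $\omega$ is coclosed,
\[
ct-O(t^{3/2})\le|\langle w|\omega|^2\rangle|=|\langle\omega\cdot(d+i\omega)w\rangle|\ll\sqrt{\lambda't}.
\]
This is false if first $t$, and then $\lambda'$, is small enough.
\end{proof}

Let $\sG=\mathrm{PSL}(2,\RR)$. Let $\pi$ be its representation on $L^2_0(\Gamma\backslash\sG)$ or, on the event of Lemma \ref{lemGap}, on $L^2(\Gamma\backslash\sG,\chi^2)$.

\begin{lem}\label{lemMix}
There is $c_*\in(0,1)$ such that $\|\pi(k)\|\ll e^{(1-c_*)r}$ for every function $k$ on $\sG$ with $|k|\le1$ and support in $\{\mathsf g:d(o,\mathsf go)\le r+1\}$.
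\end{lem}

\begin{proof}
The constituents of $\pi$ are tempered, or are complementary series with Laplace eigenvalue at least $\min(\lambda_*,\lambda')$. Hence $(\pi\otimes\bar\pi)^{\otimes n}$ is weakly contained in the regular representation, for an $n$ depending only on that bound \cite{CHH,Nevo}. In the regular representation, the average over the stated ball has norm $\ll(1+r)e^{-r/2}$. This bounds the average of $|\langle\pi(\mathsf g)v,v'\rangle|^{2n}$ for unit vectors $v,v'$. Jensen's inequality gives the claim with $c_*=1/(5n)$.
\end{proof}

\section{The resolvent}\label{secRes}

We consider $z=\frac14+s^2$ with $\Re z\in I$ and $0<|\Im z|\le\eta_0$. We choose $s$ with $b:=\Im s>0$, and fix $\eta_0$ so small that $b\le c_*/240$.

Let $\Phi(t)$ be the spherical function and $G_\HH(t)$ the Green's function of $\HH$, as functions of the distance. As $t\to\infty$,
\[
\Phi\sim c_+e^{(-1/2+is)t}+c_-e^{(-1/2-is)t},\qquad4s^2c_+c_-=\sc:=\frac{4s\coth\pi s}{\pi},
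\]
and $G_\HH$ is asymptotic to a multiple of $e^{(-1/2+is)t}$. Each exponential carries a relative error $O(e^{-t})$, also after differentiation. Radial solutions $u,v$ of $\Delta u=zu$ satisfy
\[
2\tanh(t/2)u'v'=\big[(\cosh t-1)(u'v'+zuv)+\tfrac12\sinh t\,(uv)'\big]'.
\]
Using the Wronskian $2\pi\sinh t\,(\Phi G_\HH'-\Phi'G_\HH)=-1$, we obtain
\begin{equation}\label{constants}
4\int_0^\infty\tanh(t/2)\,\Phi'G_\HH'\,dt=\frac{is}\pi+\frac1{2\pi},\qquad4\int_0^\infty\tanh(t/2)\,\Phi'^2\,dt=\sc,
\end{equation}
the second identity for real $s$. At $z=E\pm i0$ we have $is/\pi=\pm i\pi\sc\varrho(E)$ and $\Im G_\HH(0)=\pm\pi\varrho(E)$.

We shall use the following \emph{mean value property}. If $|(\Delta-z)\psi|\le\epsilon$ on $\HH$, then the circular mean of $\psi$ about $p$ differs from $\psi(p)\Phi$ by $O(\epsilon)$ in $C^1$. This follows by variation of constants, since all radial solutions decay exponentially.

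Put $F_\HH(t)=\zeta(t-\ell)G_\HH(t)$. For $\frac12\le a\le1$ and $t'=d(x,v)$, the mean of $e^{-ad(\cdot,v)}$ over the circle of radius $t$ about $x$ is $\ll(1+t)e^{-a\max(t,t')-(1-a)\min(t,t')}$. It follows that, for $0\le r,r'\le\ell$,
\begin{align}
\int_{d(p,q)\ge r'}e^{-d(p,q)}|\nabla F_\HH(q,v)|\,dq&\prec e^{-r'/3}e^{-(1/2+b)d(p,v)},\label{conv1}\\
\int_{r\le d(x,p)\le r+1}e^{-(1/2-b)r}e^{-(1/2+b)d(p,v)}\,dp&\prec e^{-d(x,v)/3}.\label{conv2}
\end{align}

Let $G=G_z$ be the kernel of $(\Delta_\chi-z)^{-1}$, viewed on $\HH\times\HH$, and put
\[
F(x,y)=\sum_\gamma\chi(\gamma)F_\HH(x,\gamma y),\qquad R=R_z=G-F.
\]
Each $R(x,y)$ is a smooth function on $\TT$, and $R_{\bar z}(x,y)=\overline{R_z(y,x)}$. We have $R=GB=BG$, where $B$ is the periodisation of a smooth kernel of size $e^{-(1/2+b)\ell}$ supported in $\ell\le t\le\ell+1$. By Cauchy-Schwarz,
\begin{equation}\label{initial}
\|R\|_\infty:=\sup_{x,y}|R(x,y)|\prec e^{-b\ell}/|\Im z|.
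\end{equation}
We call $R_z(\cdot,y)$ a \emph{column} and $R_z(y,\cdot)$ a \emph{row}, with \emph{source} $y$. Both solve $(\Delta-z)\psi=O_\prec(e^{-\ell/2})$, with the same bound on the derivatives of the right side. So, up to $O_\prec(e^{-\ell/2})$, the derivatives of $\psi$ are averages of $\psi$ over unit balls against smooth kernels. In particular, if $\|R\|_\infty\le\Lambda$ with $\Lambda\ge e^{-\ell/8}$, then the derivatives of $R$ are $\prec\Lambda$.

For harmonic $\omega$ let $J_\omega=-2i\,\omega\cdot\nabla$ and $J_a=J_{\omega_a}$. For an operator $U$ put $S[U]=\sum_aJ_aUJ_a$, so that
\[
S[U]\psi(p)=-4\int\nabla_pU(p,q)\cdot K(p,q)\nabla\psi(q)\,dq.
\]

\begin{lem}\label{lemS}
We have $\kappa=\frac1{2\pi}+O(\tau+e^{-\ell})$. If $\psi$ is $\chi$-automorphic, $|\psi|+|\nabla\psi|\le\Lambda$ and $|(\Delta-z)\psi|\le\epsilon$, then
\[
S[F]\psi=\Big(\frac{is}\pi+\frac1{2\pi}\Big)\psi+O_\prec\big(\Lambda\tau+\Lambda e^{-\ell/2}+\epsilon\big).
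\]
\end{lem}

\begin{proof}
The first claim is \eqref{Kapprox} on the diagonal. For the second, unfold the integral to $\HH$ and insert \eqref{Kapprox}. By \eqref{conv1}, the terms $\gamma\ne1$ contribute $\prec\Lambda\tau(p)$. The term $\gamma=1$ equals $4\int\tanh(t/2)F_\HH'\,\tilde\psi'\,dt$, where $\tilde\psi$ is the circular mean about $p$. Now use the mean value property and \eqref{constants}.
\end{proof}

\begin{lem}\label{lemVar}
For every harmonic form $\omega$,
\begin{equation}\label{variation}
\partial_\omega R(x,y)=i\Big(\int_y^x\omega\Big)R(x,y)-(FJ_\omega R+RJ_\omega F+RJ_\omega R)(x,y)+O_\prec(e^{-\ell/4}\|\omega\|_2),
\end{equation}
and the $x$-gradient of the error obeys the same bound. If $\|R\|_\infty\le\Lambda$ and $\Lambda\ge e^{-\ell/8}$, then
\begin{equation}\label{lip}
|\partial_\omega R(x,y)|\prec\Lambda\big(\|\omega\|_2+\Lambda\|\omega\|_1\big).
\end{equation}
\end{lem}

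\begin{proof}
Conjugation by $\exp(i\int_o^x\theta)$ turns $\Delta_\chi$ into $(d+i\theta)^*(d+i\theta)$ on $L^2(X)$. Hence $\partial_\omega G=i(\int_y^x\omega)G-GJ_\omega G$. Write $\omega=d\xi$ on $\HH$. Direct differentiation shows that $\partial_\omega F$ is $i(\int_y^x\omega)F$ minus the periodisation of $i[\xi,F_\HH]$. It is therefore enough to bound the kernel of $F_\HH J_\omega F_\HH-i[\xi,F_\HH]$ at $(x,y)$.

This kernel vanishes unless $d(x,y)\le2\ell+2$, and it depends only on $\xi$ in $B(x,4\ell)$. In the disc model centred at $x$, redefine $\xi$ outside that ball by reflection in its boundary circle. The new $\xi$ is bounded. By conformal invariance of the Dirichlet integral, and \eqref{loops}, we have $\|d\xi\|_{L^2(\HH)}\prec\|\omega\|_2$. The operator $J=i[\Delta,\xi]$ agrees with $J_\omega$ in the ball, and $G_\HH JG_\HH=i[\xi,G_\HH]$ exactly.

Subtract this identity. Each remaining term contains the smooth factor $G_\HH-F_\HH$, on which we let $J$ act. That factor and its derivatives are $\ll e^{-\ell/2}$ pointwise and $\ll e^{-\ell/4}$ in $L^4(\HH)$. Away from its singularity, $G_\HH$ and its derivatives are bounded in $L^4(\HH)$. The singularities of $G_\HH$ and $\nabla G_\HH$ are integrable, and near them $|\omega|\ll\|\omega\|_2$. H\"older's inequality with exponents $(4,2,4)$ now gives \eqref{variation}, with its gradient.

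For \eqref{lip}, bound $RJ_\omega R$ by $\Lambda^2\|\omega\|_1$. In the terms with $F$, use Cauchy-Schwarz and $\int_{t\ge1}|\nabla F_\HH|^2\ll\ell$.
\end{proof}

\section{Main lemmas}\label{secMain}

Let $z_1,\dots,z_n$ be spectral parameters, with $n\le4$. We assume that they all lie in $\{z_1,\bar z_1\}$, or that they all lie within $V^{-1/2}$ of a point of $I$. Fix $\epsilon>0$ and numbers $\Lambda_j\in[e^{-\ell/8},V^{-\epsilon}]$. \emph{All estimates in this section are asserted on the event that $\|R_{z_j}\|_\infty\le\Lambda_j$ for every $j$.} Put
\[
\Lambda=\max_j\Lambda_j,\qquad r=\tfrac1{10}\log(1/\Lambda),\qquad r'=\frac{c_*r}{20},\qquad\delta=e^{-r'/3}.
\]
Thus $\delta$ is a fixed positive power of $\Lambda$, and $r\le\ell/80$. Let $\psi_1=R_{z_1}(\cdot,y_1)$. For $j\ge2$, let $\psi_j$ be a row or a column of $R_{z_j}$ with source $y_j$, and put $\varepsilon_j=1$ for a row and $\varepsilon_j=-1$ for a column.

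With $\Phi=\Phi_{z_1}$, let $\phi$ be the multiple of the radial function $(\Delta-z_1)(\zeta(t-r)\Phi)$ that satisfies
\begin{equation}\label{normal}
-\frac1\pi\int_\HH\tanh(t/2)\,\phi'\,\Phi=1.
\end{equation}
It is supported in the shell $r\le t\le r+1$, and $\int_\HH\phi\Phi=0$. To see that the normalisation is harmless, note that the vector field $\tanh(t/2)\partial_t$ has divergence $1$. Integrating by parts twice, the left side of \eqref{normal} for the unnormalised function is
\[
2\int\zeta'(t-r)(\Phi\Phi''-\Phi'^2)\sinh t\,dt+o(1)=\sc+o(1).
\]
Hence $|\phi|+|\phi'|\ll e^{-(1/2-b)r}$.

Our basic vector field is
\[
Z^x=\sum_a\omega_a\int\phi(x,p)J_a\psi_1(p)\,dp=2i\int K(\cdot,p)\nabla_p\phi(x,p)\,\psi_1(p)\,dp.
\]
By \eqref{push},
\begin{equation}\label{Zbounds}
\|Z^x\|_\infty\prec e^{-r/3}\Lambda_1,\qquad\|Z^x\|_1\prec e^r\Lambda_1,\qquad\|Z^x\|_2^2\prec e^{(2b-1)r}\int_{r\le d(x,p)\le r+1}|\psi_1|^2.
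\end{equation}

Call a pair of points \emph{near} if their distance is at most $r'$. For a function $h$ of two points, define
\begin{align*}
\cC h(x,v)&=4\iint\nabla_p\phi(x,p)\cdot K(p,q)\nabla_qF_\HH(q,v)\,h(p,q)\,dp\,dq,\\
\cT h(x,v)&=4\iint_{d(p,q)\le r'}\nabla_p\phi(x,p)\cdot K_\HH(p,q)\nabla_qF_\HH(q,v)\,h(p,q)\,dp\,dq,
\end{align*}
the second for near pairs $(x,v)$ only. Here $F_\HH$ has parameter $z_j$ if $h=\psi_1\otimes\psi_j$, and $z_1$ if $h=R_{z_1}$. The operator $\cT$ is deterministic and commutes with $\sG$. Its kernel is $\ll e^{-r+2r'}$, and $\|\cT\|_{L^\infty\to L^\infty}\prec1$ by \eqref{conv1} and \eqref{conv2}. If $h$ transforms by a unitary character in its second variable, then the same two estimates and \eqref{Kapprox} give
\begin{equation}\label{CT}
\cC h(x,v)=\sum_{\gamma:\,d(x,\gamma v)\le r'}e_\gamma\,\cT h(x,\gamma v)+O_\prec(\delta\|h\|_\infty).
\end{equation}
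Here $|e_\gamma|=1$, $e_1=1$, and the sum has $\prec1$ terms.

\begin{lem}\label{lemDiv}
We have
\begin{equation}\label{master}
\dv Z^x=\psi_1(x)-\cC R_{z_1}(x,y_1)+O_\prec(\delta\Lambda_1).
\end{equation}
For $j\ge2$ we have $\partial_{Z^x}\psi_j(v)\prec\Lambda_1\Lambda_j$. If $x$ and $y_j$ are at distance more than $r'$ on $X$, then
\begin{equation}\label{contract}
\partial_{Z^x}\psi_j(v)=-\varepsilon_j\,\cC(\psi_1\otimes\psi_j)(x,v)+O_\prec(\delta\Lambda_1\Lambda_j).
\end{equation}
\end{lem}

\begin{proof}
Insert \eqref{variation} in $\dv Z^x=2i\sum_a\int\omega_a(p)\cdot\nabla_p\phi(x,p)\,\partial_aR(p,y_1)\,dp$.

The term $RJF$ gives exactly $-\cC R(x,y_1)$. The term $RJR$ is $\prec e^r\Lambda_1^2$, and the error term is $\prec e^{r-\ell/4}$. The term $FJR$ is $-\int\phi(x,p)S[F]\psi_1(p)\,dp$. By Lemmas \ref{lemThin} and \ref{lemS}, the mean value property and $\int\phi\Phi=0$, it is $\prec e^{-r/3}\Lambda_1+e^{r-\ell/2}$.

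In the phase term, write $\int_{y_1}^p=\int_{y_1}^x+\int_x^p$. The first part gives $i\int_{y_1}^xZ^x\prec e^{-r/3}\Lambda_1$. The second gives
\begin{equation}\label{phase}
-2\int\nabla_p\phi(x,p)\cdot\Big(\int_{[x,p]}K(p,\cdot)\Big)\psi_1(p)\,dp.
\end{equation}
With $K_\HH$ in place of $K$, the inner integral is the radial covector of length $\frac1{2\pi}\tanh(d(x,p)/2)$. By \eqref{normal} and the mean value property, the result is $\psi_1(x)+O_\prec(e^{r-\ell/2})$.

It remains to bound the terms $\gamma\ne1$ of \eqref{Kapprox}. For $v\in[x,p]$, the triangle inequality gives $2d(p,\gamma v)\ge d(p,\gamma p)+d(p,\gamma x)-r-1$. Their contribution to \eqref{phase} is thus
\[
\prec e^{br}\Lambda_1\sum_{\gamma\ne1}\int_{r\le d(x,p)\le r+1}e^{-d(p,\gamma p)/2}e^{-d(p,\gamma x)/2}\,dp,
\]
where the sum has $\prec1$ terms, restricted as in the definition of $\tau$. The region $d(p,\gamma x)\ge r/4$ contributes $\prec e^{-r/8}$ to the sum, by Lemma \ref{lemThin}. On its complement $d(p,\gamma p)\ge3r/4$, and the integral is $\ll e^{-3r/8}e^{r/8}$. All errors are therefore $\prec\delta\Lambda_1$, which proves \eqref{master}.

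For \eqref{contract}, apply \eqref{variation} with $\omega=Z^x$. By \eqref{Zbounds}, the phase term, the term $RJR$ and the error are $\prec\delta\Lambda_1\Lambda_j$. The term in which $F$ is attached to $v$ equals $-\varepsilon_j\cC(\psi_1\otimes\psi_j)(x,v)$. The term in which $F$ is attached to $y_j$ has the form $\pm\cC h(x,y_j)$ with $|h|\le\Lambda_1\Lambda_j$. Now use \eqref{CT}.
\end{proof}

A deterministic complex measure $f$ on tuples $(x_1,\dots,x_n)$ is called \emph{spread} if it has the following properties. Every $x_j$ is near $x_1$, and $|f|$ has mass $\prec1$. The $x_1$-marginal of $|f|$ is supported in a ball of radius $r+1$ and has density $\prec e^{-r+2r'}$. For each near pair $(x,v)$, the functional $h\mapsto\cT h(x,v)$ is a spread measure.

\begin{lem}[Wick rule]\label{lemWick}
For a spread measure $f$ on pairs, $\int(R_{z_1}-\cT R_{z_1})\,df\prec\delta\Lambda_1$. For a spread measure $f$ on $n$-tuples,
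\[
\int\Big[\prod_j\psi_j(x_j)-\sum_{j\ge2}\varepsilon_j\,\cT(\psi_1\otimes\psi_j)(x_1,x_j)\prod_{k\ne1,j}\psi_k(x_k)\Big]df\prec\delta\prod_j\Lambda_j.
\]
\end{lem}

\begin{proof}
Let $Y$ be the left side of the second estimate, and put
\[
\alpha=\delta\prod_j\Lambda_j,\qquad Z=\int Z^{x_1}\prod_{j\ge2}\psi_j(x_j)\,df,\qquad\vartheta=\prod_j\zeta\big(\|R_{z_j}\|_\infty/\Lambda_j-1\big).
\]
The preceding estimates hold on the support of $\vartheta$.

Call $x_1$ exceptional if it is within $r'$ of a source on $X$, or if $d(x_1,\gamma x_1)\le2r'$ for some $\gamma\ne1$. By Lemma \ref{lemThin}, the exceptional points in the ball have area $\prec e^{r'}$, so they carry $|f|$-mass $\prec e^{-r+3r'}\le\delta$. For the other points, \eqref{CT} has no terms when $v$ is a source, and only the term $\gamma=1$ when $v=x_j$. Lemma \ref{lemDiv} therefore gives $\dv Z-Y\prec\alpha$.

Next, $Z=\int K(\cdot,p)\xi(p)\,dp$, where $|\xi|\ll(|\phi'|*f_1)\prod\Lambda_j$ and $f_1$ is the marginal density. We have $\|f_1\|_2\prec e^{-r/2+r'}$. Convolution by $|\phi'|$ has norm at most $\int|\phi'|\Phi_{1/4}\prec e^{br}$ on $L^2(\HH)$. Hence \eqref{push} gives
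\[
\|Z\|_2+\Lambda\|Z\|_1\prec(e^{-r/3}+e^r\Lambda)\prod\Lambda_j\ll\delta\alpha.
\]
By \eqref{lip}, $\partial_Z\vartheta\prec\alpha$ and $|\partial_ZY|+|\partial_Z\overline Y|\prec\alpha^2$. Lemma \ref{lemStein} now applies.

The first estimate is proved in the same way, with $Z=\int Z^{x_1}df$ and the source $y_1=x_2$.
\end{proof}

Write $\langle R\rangle$ for the average of $R(x,x)$ over $X$.

\begin{prop}\label{propMix}
Uniformly on near pairs $(x,v)$,
\begin{align*}
\cT R_{z_1}&=\Phi_{z_1}\langle R_{z_1}\rangle+O_\prec(\delta\Lambda_1),\\
\cT(\psi_1\otimes\psi_j)&=\Phi_{z_j}\langle\psi_1\psi_j\rangle+O_\prec(\delta\Lambda_1\Lambda_j)&&\text{if $\psi_j$ is a row},\\
\cT(\psi_1\otimes\psi_j)&=O_\prec(\delta\Lambda_1\Lambda_j)&&\text{if $\psi_j$ is a column}.
\end{align*}
\end{prop}

\begin{proof}
Let $h$ be one of the three functions, divided by $\Lambda_1$ or by $\Lambda_1\Lambda_j$. Apply Lemma \ref{lemWick} to the spread measures given by $\cT$. This gives $\cT h=\pm\cT^2h+O_\prec(\delta)$, with the minus sign only in the third case. Hence, for every fixed $k$,
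\begin{equation}\label{iterate}
\cT h=(\pm1)^{k-1}\cT^kh+O_\prec(\delta).
\end{equation}

Near pairs are parametrised by $\sG\times[0,r']$, with measure $\sinh t\,d\mathsf g\,dt$. For each $t$, the function $h$ lies in $L^2(\Gamma\backslash\sG)$ in the first two cases, and in $L^2(\Gamma\backslash\sG,\chi^2)$ in the third. Let $\Pi$ be the average over $\Gamma\backslash\sG$ in the first two cases, and let $\Pi=0$ in the third. Then $\Pi$ commutes with $\cT$.

For fixed input and output distances, $\cT$ is a convolution on $\sG$ by a function of size $\ll e^{-r+2r'}$, supported as in Lemma \ref{lemMix}. So on the kernel of $\Pi$ its $L^2$ norm is $\ll e^{3r'-c_*r}\ll e^{-c_*r/2}$. Its norm from $L^2$ to $L^\infty$ is $\prec1$, and $\|h\|_2\ll V$. Since $r\gg\epsilon\log V$, we can fix $k$ so that $\cT^k(h-\Pi h)\prec V^{-1}$. With \eqref{iterate}, this settles the third case.

In the first two cases, apply Lemma \ref{lemWick} to the uniform measure on pairs at distance $t$ whose first point lies in a given ball of radius $r$. Averaging over the centre of the ball gives $\Pi h=\cT\Pi h+O_\prec(\delta)$. Therefore $\cT h=\Pi h+O_\prec(\delta)$, and the mean value property evaluates $\Pi h$.
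\end{proof}

\section{The local law}\label{secLocal}

\begin{prop}\label{propLocal}
There is $c_1>0$ such that, for every $\epsilon>0$,
\[
\|R_z\|_\infty\prec(V\eta)^{-1/2}+V^{-c_1}\qquad(\Re z\in I,\ \ V^{-1+\epsilon}\le\eta=|\Im z|\le\eta_0).
\]
\end{prop}

\begin{proof}
Let $b_0$ be the least value of $b$ when $\eta=\eta_0$. Choose $c_1\le\frac18$ with $V^{-c_1}\ge e^{-b_0\ell/2}$. Let $0<\epsilon'<\epsilon/4$, and put $\Lambda=V^{\epsilon'}(V\eta)^{-1/2}+V^{-c_1}$. We claim that, for some $c'>0$ depending on $\epsilon'$,
\begin{equation}\label{improve}
\|R\|_\infty\prec V^{-c'}\Lambda\qquad\text{on the event }\|R\|_\infty\le\Lambda.
\end{equation}
By \eqref{initial}, this event holds at $\eta=\eta_0$. Continuity in $\eta$ and \eqref{improve} then give the proposition.

We prove \eqref{improve} by two applications of Lemma \ref{lemStein}, with cutoffs as in Lemma \ref{lemWick}. Doubling $\Lambda$ where necessary, we may use earlier estimates on the whole support of the cutoff.

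First take $Z=V^{-1}\sum_a\Tr(J_aR)\,\omega_a$. This is $-2iV^{-1}$ times the harmonic projection of $\nabla_xR(x,y)|_{y=x}$, so $\|Z\|_2\prec V^{-1/2}\Lambda$ and $\|Z\|_1\prec\Lambda$. By Lemma \ref{lemVar} and cyclicity of the trace,
\[
\dv Z=-2\langle(S[F]-\kappa)R\rangle-\langle S[R]R\rangle+O_\prec(e^{-\ell/4}).
\]
By Lemmas \ref{lemThin} and \ref{lemS}, this is $-\frac{2is}\pi\langle R\rangle+O_\prec(\Lambda^2)$. Lemma \ref{lemStein} and \eqref{lip} give $\langle R\rangle\prec\Lambda^{3/2}$. By Proposition \ref{propMix} and \eqref{CT}, it follows that $\cC R\prec\delta\Lambda$ everywhere. So \eqref{master} becomes
\[
\dv Z^x=R(x,y)+O_\prec(\delta\Lambda),\qquad\psi_1=R(\cdot,y).
\]

The identity $GG^*=\Im G/\Im z$ gives $\langle|\psi_1|^2\rangle\prec(V\eta)^{-1}$. Apply Lemma \ref{lemWick} and Proposition \ref{propMix} to $\psi_1$ and the row $\overline{\psi_1}$, with the uniform measure on the shell about $x$. By \eqref{Zbounds}, we get
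\[
\|Z^x\|_2^2\prec e^{2br}\big((V\eta)^{-1}+\delta\Lambda^2\big).
\]
Our choice of $\eta_0$ gives $e^{2br}\le\delta^{-1/2}$. Since $b\ll\eta$, we also have $e^{2br}(V\eta)^{-1}\ll(V\eta)^{-1}+V^{-1/2}$. Hence $\|Z^x\|_2+\Lambda\|Z^x\|_1\prec V^{-2c'}\Lambda$ for some small $c'>0$. Lemma \ref{lemStein}, with $Y=R(x,y)$ and $\alpha=V^{-c'}\Lambda$, proves \eqref{improve}.
\end{proof}

\section{The covariance of the flux}\label{secCov}

We now fix $E$, and take $\sc$ and $\varrho$ at this energy. We pass to the scale of the level spacing by setting
\[
H=V(\Delta_\chi-E),\qquad\cG(w)=(H-w)^{-1},\qquad A_a=V^{1/2}J_a,\qquad\sD_a=V^{-1/2}\partial_a.
\]
Traces of products of these operators do not depend on the gauge. We may thus differentiate them with $\Delta_\chi=(d+i\theta)^*(d+i\theta)$ acting on $L^2(X)$, where
\[
\sD_aH=A_a,\qquad\sD_{a'}A_a=2\,\omega_a\cdot\omega_{a'}.
\]
Let $x_i$ and $u_i$ be the eigenvalues and orthonormal eigenfunctions of $H$. Put $\sS[U]=\sum_aA_aUA_a$ and
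\[
C_{ijkl}=\sum_a(A_a)_{ij}(A_a)_{kl},\qquad T_{ijkl}=C_{ijkl}-\sc\,\delta_{il}\delta_{jk}.
\]
Thus $T$ is the difference between the covariance of a Gaussian change of flux and that of a GUE matrix. The aim of this section is the following estimate. Put $L=V^{c_1/100}$.

\begin{prop}\label{propT}
There is $c_2>0$ such that $M=V^{c_2}$ satisfies $M\le L^{1/10}$ and
\[
\EE\sum_{|x_i|,|x_j|,|x_k|,|x_l|\le2M}|T_{ijkl}|^2\ll M^{-10}.
\]
\end{prop}

We first record consequences of the local law. We call $[-2L,2L]$ the \emph{window}, and write $Q$ for the corresponding spectral projection. Proposition \ref{propLocal} gives $\Im G(x,x)\prec1$ at $\eta=V^{-1+\epsilon}$. So each unit interval in the window contains $\prec1$ eigenvalues, and their eigenfunctions satisfy
\[
|u_i|+|\nabla u_i|\prec V^{-1/2}.
\]
For $k,l$ in the window, Lemma \ref{lemK} then shows that the form $\sum_a(A_a)_{kl}\omega_a$ is pointwise $\prec V^{-1/2}$. By Bessel's inequality,
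\begin{equation}\label{bessel}
\sum_i\big(|C_{ijkl}|^2+|T_{ijkl}|^2\big)\prec1\qquad(j,k,l\text{ in the window}),
\end{equation}
and likewise with any other index unrestricted.

Let $|w|\le4L$ and $|\Im w|\ge V^\epsilon$, and let $\varsigma(w)=i\pi\operatorname{sign}\Im w$. Write $G=F+R$, and apply Lemma \ref{lemS} to the $u_j$. With Lemma \ref{lemThin} and Proposition \ref{propLocal}, this gives
\begin{equation}\label{self}
\big\|Q\big(\sS[\cG(w)]-\kappa-\sc\varrho\,\varsigma(w)\big)Q\big\|\prec|\Im w|^{-1/2},\qquad\|\sS[\cG(w)]u_j\|_2\prec1
\end{equation}
for $j$ in the window. For two such points $w,w'$, the diagonal of $G=F+R$ gives
\begin{equation}\label{trace}
\Tr\big(\cG(w)-\cG(w')\big)=\varrho\big(\varsigma(w)-\varsigma(w')\big)+O_\prec\big(|\Im w|^{-1/2}+|\Im w'|^{-1/2}\big).
\end{equation}

Let $\zeta_L(x)=\zeta(|x|/L-1)$. For $|w|\le L/2$, the Helffer-Sj\"ostrand formula gives
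\begin{equation}\label{HS}
\frac{\zeta_L(x)-1}{x-w}=\int\frac{d\nu_w(w')}{x-w'}.
\end{equation}
Here $\nu_w$ is a complex measure of total mass $-1$, supported in $|w'|\le4L$, with density $\ll_nL^{-2}(|\Im w'|/L)^n$. The exponent $n$ can be taken as large as we wish, so the region $|\Im w'|\le V^\epsilon$ never contributes. Explicitly, $d\nu_w=\bar\partial\tilde\zeta_L(w')\,d^2w'/\pi(w'-w)$, for an almost analytic extension $\tilde\zeta_L$ equal to $1$ on $|w'|\le L$. We put
\[
f_w(x)=\frac{\zeta_L(x)}{x-w},
\]
and use the same symbol for the operator $f_w(H)$.

\begin{lem}\label{lemApriori}
There is $c_3>0$ such that, for $|\Re w_j|\le L$ and $M_j=|\Im w_j|\in[V^\epsilon,L]$,
\[
\sum_{i_1,\dots,i_4}|T_{i_1i_2i_3i_4}|^2\prod_j|\Im f_{w_j}(x_{i_j})|\prec\big(\min_jM_j\big)^{-2c_3}\prod_jM_j^{-1/2}.
\]
\end{lem}

\begin{proof}
We use Section \ref{secMain} with $z_j=E+w_j/V$ or its conjugate, and $\Lambda_j=V^{\epsilon'}M_j^{-1/2}$ for arbitrarily small $\epsilon'$. Let $\psi_1,\psi_3$ be rows and $\psi_2,\psi_4$ columns, with arbitrary sources. We first show that
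\begin{equation}\label{quartic}
\frac1V\sum_a\int_X\psi_1J_a\psi_2\int_X\psi_3J_a\psi_4=\sc\langle\psi_1\psi_4\rangle\langle\psi_3\psi_2\rangle+O_\prec\Big(\Lambda^c\prod\Lambda_j\Big).
\end{equation}
By Lemma \ref{lemK}, we may replace $P$ by the heat operator at time $\sigma=r'/50$, and truncate its kernel at distance $20\sigma$. The left side becomes
\[
-4\Big\langle\int_{d(p,q)\le20\sigma}\psi_1(p)\nabla\psi_2(p)\cdot K_\sigma(p,q)\nabla\psi_4(q)\,\psi_3(q)\,dq\Big\rangle.
\]
Write the gradients as local averages, and the average over $p\in X$ as an average of averages over balls of radius $r$. This is now an average of integrals against spread measures. Apply Lemma \ref{lemWick} and Proposition \ref{propMix}, with the column $\psi_2$ as the first function.

The contraction of $\psi_2$ with $\psi_4$ is negligible. Its contraction with $\psi_1$ gives $\nabla\Phi(0)=0$. Its contraction with $\psi_3$ gives $\nabla_p\Phi(p,q)\langle\psi_3\psi_2\rangle$. The remaining factors are then averaged over $\Gamma\backslash\sG$, and give $\nabla_q\Phi(p,q)\langle\psi_1\psi_4\rangle$ by the mean value property. All the spherical functions may be taken at $E$. By Lemma \ref{lemK} and \eqref{constants},
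\[
-4\int_{d(p,q)\le20\sigma}\nabla_p\Phi\cdot K_\sigma\nabla_q\Phi\,dq=\sc+O(e^{-\sigma/4}).
\]
This proves \eqref{quartic}.

Fix a smooth compactly supported radial kernel whose Selberg transform $\hat k$ is non-negative, and positive on $I$. Put $W_j=\hat k(\Delta_\chi)|\Im G_{z_j}|$. The rows and columns of $W_j$, and their derivatives in the source, are sums of two parts. One is a local average, over the source, of rows or columns of $R_{z_j}-R_{\bar z_j}$. The other comes from $F$; it is $\prec1$ in $C^1$ and is supported on an area $\ll e^\ell$. Terms containing a part of the second kind contribute $\prec e^\ell/V$ to either side of \eqref{quartic}. So \eqref{quartic} also holds for the rows and columns of the $W_j$.

View $T$ as the operator $V\sum_aJ_a\otimes J_a-\sc\,\mathrm{Flip}$. We have shown that the kernel of $(W_1\otimes W_3)T(W_2\otimes W_4)$, with its derivatives, is $\prec V^2\Lambda^c\prod\Lambda_j$. Taking the trace against $T$ costs a factor $\prec V^2$, by Lemma \ref{lemK}. The result is $\sum|T_{i_1i_2i_3i_4}|^2\prod_j(W_j)_{i_ji_j}$, and $(W_j)_{ii}\gg V|\Im f_{w_j}(x_i)|$. The lemma follows.
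\end{proof}

Lemma \ref{lemApriori} does not control individual entries of $T$. We now show that the bound it gives at a large scale persists at smaller scales.

\begin{proof}[Proof of Proposition \ref{propT}]
A \emph{diagram} consists of two copies of $T$, called vertices, and four edges. Each edge joins a column index ($j$ or $l$) of a vertex to a row index ($i$ or $k$) of a vertex, and every index is used once. Placing operators $U_1,\dots,U_4$ on the edges and contracting gives a number $\cD[U_1,\dots,U_4]$. The two vertices carry the same number of loops, namely $0$, $1$ or $2$.

Let $M=V^{c_2}$, with $c_2$ to be chosen. For bounded $n$, put
\[
\cW_n=\{w:|\Re w|\le nL^{1/2},\ 2^{-n}M\le|\Im w|\le L/4\}.
\]
For $p=1,2$, let $\fd_p(n)$ be the supremum of $|\EE\,\cD[f_{w_1},\dots,f_{w_4}]|$ over all $w_j\in\cW_n$ and all diagrams with at most $p$ loops at each vertex.

\smallskip\noindent\emph{Step 1: general bounds.}
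Suppose that the edges carry functions $f_w$. Define the \emph{norm} of a vertex by contracting its loops, weighting each other index by $|f_w|^{1/2}$ for the function on its edge, and taking the $\ell^2$ norm. By Cauchy-Schwarz, a contraction of two or three vertices is bounded by the product of their norms. We have
\[
|f_w|\ll\sum_m|\Im f_{\Re w+i2^m|\Im w|}|,
\]
where the sum is over $m\ge0$ with $2^m|\Im w|\le L/4$. Hence the squared norm of a vertex with at most $p$ loops is bounded by a combination of $\prec1$ diagrams of the same kind. If the parameters lie in $\cW_n$, its expectation is $\prec\fd_p(n)$.

Suppose that all edges at a vertex have $|\Im w|\gg M_1$. Then
\begin{equation}\label{apriori}
\text{its norm is }\prec M_1^{-c_3},\qquad\text{and }\prec M_1^{-1-c_3}\text{ if it has no loop}.
\end{equation}
The second bound is Lemma \ref{lemApriori}. For the first, split the sum in each loop into dyadic ranges $|x_i-\Re w|\asymp M'$, starting from $|x_i-\Re w|\le|\Im w|$. Such a range contains $\prec M'$ indices, so Cauchy-Schwarz costs $M'^{1/2}$. This is cancelled by the factor that Lemma \ref{lemApriori} gives for two indices at scale $M'$.

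We also have $\sum_i|f_w(x_i)|\prec1$. So by \eqref{bessel}, if one edge carries an operator $U=UQ$ and the others carry functions $f_w$, then
\begin{equation}\label{crude}
\cD\prec\sum_j\|Uu_j\|_2.
\end{equation}
The same holds with $U^*$ in place of $U$. We call a term \emph{negligible} if it is $\prec1/L$.

\smallskip\noindent\emph{Step 2: moving one edge.}
Let $w_j\in\cW_n$, and suppose that $M_1=|\Im w_1|$ satisfies $M_1\le L^{1/2}$ and $M_1\le2|\Im w_j|$ for all $j$. Write $f=f_{w_1}$, $f_j=f_{w_j}$ and $\fd_p=\fd_p(n+1)$. We claim that
\begin{equation}\label{flow}
M_1\big|\partial_{w_1}\EE\,\cD[f,f_2,f_3,f_4]\big|\prec L^{-1/2}+M^{-c}\fd_2+(\fd_1\fd_2)^{1/2}.
\end{equation}
Here $c>0$ does not depend on $c_2$, and the last term occurs only for diagrams with two loops at each vertex.

We need one remark on products. Up to an operator that is negligible in \eqref{crude}, $ff_j$ is a superposition of functions $f_w$, $w\in\cW_{n+1}$, of total mass $\ll1/M_1$. If $|w_1-w_j|\ge M_1/4$, this is the resolvent identity. Otherwise it is Cauchy's formula on the circle of radius $M_1/2$ about $w_1$. The negligible part comes from $\zeta_L^2-\zeta_L$. In the same sense, $f^2=\partial_{w_1}f$.

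To prove \eqref{flow}, we expand the identity
\[
\sum_a\EE\,\sD_a\cD[fA_af,f_2,f_3,f_4]=0.
\]

(a) \emph{The derivative falls on a vertex.} This gives matrix elements of $\omega\cdot\omega'$, where both forms are of the type $\sum_a(A_a)_{kl}\omega_a$. These terms are $\prec1/V$.

(b) \emph{The derivative falls on $f_j$, $j\ge2$.} The entries of $\sD_af_j$ are those of $A_a$, multiplied by the divided difference
\[
f_j^{[1]}(x,x')=-f_j(x)f_j(x')+O\big(L^{-1}(h(x)+h(x'))\big),\qquad h=|f_j|+L^{-1}\mathbf 1_{[-2L,2L]}.
\]
The sum over $a$ produces a factor $C$. In the error term, at most one index lies outside the window, and it is shared by $C$ and one vertex. So this term is negligible, by \eqref{bessel}.

In the main term, write $C=T+\sc\,\mathrm{Flip}$. The part $T$ is a third vertex, with no loop. By \eqref{apriori} it contributes $\prec M_1^{-1-c_3}\fd_2$. The flip gives a diagram in which two edges carry $ff_j$. It contributes $\ll M_1^{-2}\fd_2$, up to a negligible term.

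(c) \emph{The derivative falls on $fA_af$.} By \eqref{HS},
\[
\sum_a(\sD_af)A_af=-\cG(w_1)\sS[\cG(w_1)]f-\int\cG(w')\sS[\cG(w')]f\,d\nu_{w_1}(w').
\]
By \eqref{self} and \eqref{crude}, the integral is negligible, and so is the effect of replacing the first factor $\cG(w_1)$ by $f$. The term $\sum_afA_a\sD_af$ is treated in the same way. Since $\sum_a\sD_aA_a=2\kappa$, the edge now carries $-2f(\sS[\cG(w_1)]-\kappa)f$.

Let $T[f]=Q(\sS[f]-\sc\Tr f)Q$. This is a vertex with one loop. By \eqref{HS}, \eqref{self} and \eqref{trace},
\[
Q(\sS[\cG(w_1)]-\kappa)Q=\big(\sc\varrho\,\varsigma(w_1)+\beta\big)Q+T[f]+O_\prec(L^{-1/2}),
\]
where $\beta$ is a scalar and $|\beta|+\|T[f]\|\prec M_1^{-1/2}$.

The term $\sc\varrho\,\varsigma(w_1)$ gives a non-zero constant times $\partial_{w_1}\EE\,\cD$. The last term contributes $\prec L^{-1/2}/M_1$, by \eqref{crude}. The term $\beta$ contributes $\prec M_1^{-3/2}\fd_2$, up to a negligible term, by the remark on products. For $fT[f]f$ there are three cases.
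\begin{itemize}
\item The edge is not a loop. Since $|f|^{1/2}T[f]|f|^{1/2}$ has operator norm $\prec M_1^{-3/2}$, the contribution is $\prec M_1^{-3/2}\fd_2$.
\item The edge is the only loop at its vertex. Inserting $T[f]$ leaves that vertex without a loop. By \eqref{apriori}, the contribution is $\prec M_1^{-1-c_3}\fd_2$.
\item The edge is one of two loops. Inserting $T[f]$ leaves its vertex with one loop. The new vertex has norm at most $\|T[f]\|\sum_i|f(x_i)|$ and, more precisely, at most
\[
\|T[f]\|\Big(\sup|f|\sum_i|f(x_i)|\Big)^{1/2}\prec M_1^{-1}.
\]
The contribution is $\prec M_1^{-1}(\fd_1\fd_2)^{1/2}$.
\end{itemize}
This proves \eqref{flow}.

\smallskip\noindent\emph{Step 3: iteration.}
Start from any parameters in $\cW_n$. Repeatedly double the imaginary part of a parameter closest to the real axis, until all are at distance at least $L^{1/2}/2$ from it. This takes $O(\log V)$ steps, and \eqref{flow} applies during each. At the end, the diagram is $\prec L^{-c_3}$ by \eqref{apriori}. Hence
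\begin{align*}
\fd_1(n)&\prec L^{-c}+M^{-c}\fd_2(n+1),\\
\fd_2(n)&\prec L^{-c}+M^{-c}\fd_2(n+1)+\big(\fd_1(n+1)\fd_2(n+1)\big)^{1/2}.
\end{align*}
Since $\fd_2(n)\prec1$ and $\fd_2$ increases with $n$, we get $\fd_2(n)\prec L^{-c/2}+M^{-c/2}\fd_2(n+2)$. A bounded number of iterations gives $\fd_2(0)\prec L^{-c/2}$, with $c$ independent of $c_2$.

Finally, $\Im f_{iM}\gg1/M$ on $[-2M,2M]$. The expectation in the proposition is therefore $\ll M^4\fd_2(0)$. It remains to choose $c_2$ so small that $M^{15}\le\min(L^{c/2},L)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{secProof}

We use the case $\beta=2$ of the convergence criterion of Bourgade and Huang \cite[Section 1.1]{BH}, in the following form. Let $m_N$ be random Nevanlinna functions whose representing measures are point configurations, and suppose that each $m_N(w)$ has finite moments of all orders. Extend $m_N$ to the lower half-plane by reflection. Suppose that, for every $p\ge1$ and locally uniformly in non-real $w_1,\dots,w_p$,
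\begin{equation}\label{criterion}
\EE\Big[\big(m_N(w_1)^2+1\big)\prod_{j=2}^pm_N(w_j)+\sum_{j=2}^p\partial_{w_j}\frac{m_N(w_1)-m_N(w_j)}{w_1-w_j}\prod_{k\ne1,j}m_N(w_k)\Big]\to0.
\end{equation}
Then the configurations converge in distribution to the sine process of intensity $1/\pi$.

Take $M$ from Proposition \ref{propT}, and put $N=M^{1/2}$. For $w_1,\dots,w_p$ in a compact subset of $\CC\setminus\RR$, define
\[
m(w)=\sum_i\frac{\zeta_M(x_i)}{x_i-w},\qquad f(x)=\frac{\zeta_N(x)}{x-w_1},\qquad Z_a=\Tr(A_af(H)).
\]
Then $m(w_j)\prec1$. In what follows, $o(1)$ denotes a random variable whose $L^2$ norm is $O(V^{-c})$. We evaluate the identity
\begin{equation}\label{SD}
\sum_a\EE\,\sD_a\Big(Z_a\prod_{j\ge2}m(w_j)\Big)=0.
\end{equation}

We use \eqref{HS} at the scales $M$ and $N$, and write $\nu^M,\nu^N$ for the measures. Integrating \eqref{HS} over $x$ in the principal value sense, and using that $\zeta_M$ is even, gives $\int\varsigma\,d\nu^M_w\ll|w|/M$. By \eqref{trace}, it follows that
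\begin{equation}\label{mlaw}
m(w')=\varrho\,\varsigma(w')+O_\prec\big(|\Im w'|^{-1/2}+N/M\big)\qquad(|w'|\le4N,\ |\Im w'|\ge V^\epsilon).
\end{equation}

We have
\[
\sum_a\sD_aZ_a=\sum_{i,j}f^{[1]}(x_i,x_j)C_{ijji}+2\Tr(\kappa f(H)).
\]
On the support of $f^{[1]}$, one of the two arguments lies in $[-2N,2N]$. There we may insert
\[
1=\zeta_M(x_i)\zeta_M(x_j)+(1-\zeta_M(x_i))+(1-\zeta_M(x_j)).
\]
By \eqref{HS}, the last two summands, together with the term in $\kappa$, give
\[
2\sum_if(x_i)\int\big\langle u_i,(\sS[\cG(w')]-\kappa)u_i\big\rangle\,d\nu^M_{x_i}(w').
\]
By \eqref{self}, this is $\prec M^{-1/2}+N/M$.

In the first summand, Proposition \ref{propT} lets us replace $C_{ijji}$ by $\sc$, with an error $o(1)$. By \eqref{HS} at scale $N$, what remains is
\[
\sc\sum_{i,j}f^{[1]}(x_i,x_j)\zeta_M(x_i)\zeta_M(x_j)=-\sc\,m(w_1)^2-\sc\int m(w')^2\,d\nu^N_{w_1}(w').
\]
The measure has mass $-1$, and $\varsigma^2=-\pi^2$. So \eqref{mlaw} yields
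\begin{equation}\label{first}
\sum_a\sD_aZ_a=-\sc\big(m(w_1)^2+\pi^2\varrho^2\big)+o(1).
\end{equation}

Next let $h_j(x)=\zeta_M(x)/(x-w_j)$. By Proposition \ref{propT} again,
\begin{align}
\sum_aZ_a\,\sD_am(w_j)&=\sum_{i,k}f(x_i)h_j'(x_k)C_{iikk}=-\sc\sum_i\frac{\zeta_N(x_i)}{(x_i-w_1)(x_i-w_j)^2}+o(1)\notag\\
&=-\sc\,\partial_{w_j}\frac{m(w_1)-m(w_j)}{w_1-w_j}+o(1).\label{second}
\end{align}
Inserting \eqref{first} and \eqref{second} in \eqref{SD} gives \eqref{criterion} for $m$, with $\pi^2\varrho^2$ in place of $1$.

Finally, put
\[
\tilde m(w)=\sum_{|x_i|\le M}\frac1{x_i-w}+\sum_{|x_i|>M}\frac{\zeta_M(x_i)}{x_i}.
\]
This is a Nevanlinna function whose measure is $\sum_{|x_i|\le M}\delta_{x_i}$. It is bounded by a power of $V$ on compact subsets of $\CC\setminus\RR$. On such sets, $\tilde m-m$ and its derivatives are $\prec1/M$. Hence $(\pi\varrho)^{-1}\tilde m(w/\pi\varrho)$ satisfies \eqref{criterion}. The points $\pi\varrho x_i$ therefore converge to the sine process of intensity $1/\pi$. Since $\varrho x_i=V\varrho(E)(\lambda_i-E)$, Theorem \ref{thm1} follows.\qed

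\section{Random surfaces and level spacings}\label{secWP}

Theorem \ref{thm1} holds along every sequence. The convergence is therefore uniform over admissible surfaces with given constants, and over $E$ in a compact set.

\begin{proof}[Proof of Theorem \ref{thm2}]
We use three facts about the Weil-Petersson measure as $g\to\infty$. Mirzakhani \cite{Mirzakhani} showed that the spectral gap exceeds an absolute constant with probability tending to one. She also showed that the systole is less than a small $\epsilon$ with probability $O(\epsilon^2)$. Monk and Thomas \cite{MT} showed that $X$ is $(\frac12\log g)$-tangle-free with probability tending to one. On such a surface, every loop at a point $x$ of length less than $\frac14\log g$ is homotopic to a power of the shortest loop at $x$ \cite{MT}.

If the systole is at least $\epsilon$, then $d(x,\gamma^nx)\ge|n|\epsilon$ for $\gamma\ne1$. So \eqref{loops} holds with $a_*=\frac15$ and $A_*=1+2/\epsilon$. Thus $X$ is admissible, with constants depending only on $\epsilon$, outside a set of measure $O(\epsilon^2)+o(1)$. Apply Theorem \ref{thm1} conditionally on $X$, and then let $\epsilon\to0$.
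\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By the previous proof, we may assume that $X$ is admissible. Proposition \ref{propLocal} and Stieltjes inversion show that, with probability tending to one, $[E_1,E_2]$ contains $(1+o(1))\mathcal N$ eigenvalues, where $\mathcal N=V\int_{E_1}^{E_2}\varrho$.

Let $\varphi:[0,\infty)\to[0,1]$ be continuous and eventually constant, and let $p(\varphi)$ be its mean for Gaudin's distribution. Write $\xi_j$ for the points of \eqref{process}, and put
\[
Y_n(E)=\frac1n\sum_{\xi_j\in[0,n)}\varphi(\xi_{j+1}-\xi_j).
\]
By Theorem \ref{thm1}, $Y_n(E)$ converges in law to the same functional of the sine process, uniformly in $E$. The sine process is ergodic \cite{Soshnikov}, so that functional tends to $p(\varphi)$ in probability as $n\to\infty$. Hence
\[
\lim_{n\to\infty}\limsup_{g\to\infty}\sup_{E\in[E_1,E_2]}\EE\big(p(\varphi)-Y_n(E)\big)_+=0.
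\]
Integrate against $V\varrho(E)\,dE$ over $[E_1,E_2-V^{-1/2}]$. Each eigenvalue in $[E_1,E_2]$ receives weight at most $1+o(1)$, and no other eigenvalue contributes. We obtain
\[
\frac1{\mathcal N}\sum_{\lambda_j\in[E_1,E_2]}\varphi\big(V\varrho(\lambda_j)(\lambda_{j+1}-\lambda_j)\big)\ge p(\varphi)-o(1)
\]
in probability. The same bound for $1-\varphi$, together with the eigenvalue count, gives the reverse inequality.
\end{proof}

\end{document}
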